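# The S-adic conjecture with finitely many morphisms, and the structure of words of polynomial complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an infinite word has linear factor complexity if and only if it is generated by the morphisms $a\mapsto ab$ and $a\mapsto b$ on a fixed finite alphabet in such a way that certain lengths, analogous to continued fraction denominators, grow geometrically. This answers the S-adic conjecture in its original form, with a finite set of morphisms, for all infinite words. We deduce it from an S-adic characterisation of each complexity class $O(n^\alpha)$.

We also obtain sharp answers to three questions about these classes. The largest cost of a word of complexity $O(n^\alpha)$, in the sense of Cassaigne, Frid, Puzynina and Zamboni, is $\alpha-1$. The first difference of such a complexity function is $O(n^{\alpha-1}\log n)$. The exact growth threshold that forces $p(n+1)/p(n)\to1$ is $O(n^3)$.

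## 1. Introduction and results

Let $x=x_0x_1\cdots$ be an infinite word over a finite alphabet $A$. We write $\mathrm{Fac}(x)$ for its set of factors, $p(n)=p_x(n)$ for the number of factors of length $n$, and $s(n)=p(n+1)-p(n)$. For a language $S$, $p_S(n)$ is the number of its words of length $n$.

A word is *aperiodic* if it is not ultimately periodic. In that case $p(n)\ge n+1$ by the Morse–Hedlund theorem. We never assume recurrence. Logarithms are to base 2.

### 1.1 Linear complexity

A word is *$\mathcal S$-adic* if it is a limit of words $\tau_0\tau_1\cdots\tau_n(a_n)$, where the $a_n$ are letters and the morphisms $\tau_i$ belong to $\mathcal S$. The S-adic conjecture is attributed to Host. As stated in [4], it asks for a condition C such that $p_x(n)=O(n)$ if and only if $x$ has an $\mathcal S$-adic expansion satisfying C for some **finite** set $\mathcal S$. Some condition is needed, since Cassaigne observed that every word is $\mathcal S$-adic for a finite $\mathcal S$ (see [4]).

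The best previous results are the following.

- Ferenczi [6] constructed expansions with finite $\mathcal S$ for uniformly recurrent words of linear complexity, without a converse.
- Durand [3] characterised linearly recurrent words. Leroy [13] characterised minimal subshifts with $1\le s(n)\le2$.
- Espinoza [5] solved the version of the conjecture that allows infinite $\mathcal S$. He characterised minimal subshifts of linear complexity by expansions with three properties: the morphisms have bounded length, the words at each level have comparable lengths, and these words have boundedly many primitive roots. He also proved that $\mathcal S$ cannot in general be taken finite under these conditions.

For a finite alphabet $B$, let $\mathcal S_B$ be the finite set of morphisms
$$R_{ab}:a\mapsto ab,\qquad M_{ab}:a\mapsto b\qquad(a\ne b\in B),$$
each fixing the letters other than $a$. A *step* is a product of one of the forms
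$$R_{ab}^{\,e}:a\mapsto ab^e,\qquad M_{ab}R_{ab}^{\,e-1}:a\mapsto b^e\qquad(e\ge1).$$

An *elementary expansion* of $x$ consists of a finite alphabet $B$, a letter $c\in B$, a letter-to-letter morphism $\pi:B^*\to A^*$, and steps $\theta_1,\theta_2,\dots$. Writing $w_i=\pi\theta_1\cdots\theta_i$, we require that the words $w_i(c)$ be prefixes of $x$ with lengths tending to infinity. This is an expansion over the finite set $\mathcal S_B\cup\{\pi\}$.

If $\theta_i$ is $a\mapsto ab^e$ or $a\mapsto b^e$, its *increment* is
$$q_i=e\,|w_{i-1}(b)|.$$

**Theorem A.** *An infinite word $x$ satisfies $p_x(n)=O(n)$ if and only if it has an elementary expansion such that, for some integer $h\ge1$,*
$$q_j\ge2q_i\quad\text{whenever}\quad j\ge i+h.\tag{C}$$
*If $x$ is aperiodic and $p_x(n)\le Kn$ for all $n\ge1$, then $|B|$ and $h$ can be bounded by an absolute constant times $K$.*

For example, alternating steps $0\mapsto01^e$ and $1\mapsto10^e$, with varying exponents, generate Sturmian words. The lengths obey the recursion for continued fraction denominators, and (C) holds with $h=3$ whatever the exponents.

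The conjecture does not specify which conditions are admissible. Condition (C) depends only on the incidence matrices of the steps, and makes no reference to factors, periods or roots. It avoids Espinoza's obstruction because the words $w_i(a)$, $a\in B$, need not have comparable lengths.

### 1.2 Polynomial complexity

A *gauge* is a nondecreasing function $g$ on $[1,\infty)$ with $g(n)\ge n$ such that, for some $\alpha\ge1$,
$$g(tn)\le t^\alpha g(n)\qquad(t,n\ge1).$$
Examples are $n^\alpha$ and $n\log^2(2n)$.

A *desubstitution* of $x$ is a sequence of infinite words $x^{(0)}=x,x^{(1)},\dots$ and nonerasing morphisms $\sigma_k$ with $x^{(k)}=\sigma_k(x^{(k+1)})$. Let $A_k$ be the set of letters occurring in $x^{(k)}$. The *weight* of $u\in A_k^*$ is $|\sigma_0\cdots\sigma_{k-1}(u)|$. A *run* is a maximal sequence of consecutive equal letters.

**Theorem B.** *Let $x$ be aperiodic and let $g$ be a gauge. Then $p_x=O(g)$ if and only if $x$ has a desubstitution such that, for all $k$:*

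- **(B1)** *every letter of $A_k$ has weight at most $4\cdot2^k$;*
- **(B2)** *every run of $x^{(k)}$ has weight at least $2^k$;*
- **(B3)** *$x^{(k)}$ has $O(g(2^k)/2^k)$ distinct factors of length two.*

*If $p_x\le g$, the constant in (B3) depends only on $\alpha$. One may also require:*

- **(B4)** *each $\sigma_k(a)$ is either a letter or a product of two or three powers of letters, each power having weight in $[2^k,6\cdot2^k]$.*

We know of no earlier S-adic characterisation of the class $p(n)=O(n^\alpha)$ for any $\alpha>1$.

### 1.3 Cost

Cassaigne, Frid, Puzynina and Zamboni [2] define the *cost* $c(x)$ as the infimum of those $\beta\ge0$ for which $\mathrm{Fac}(x)\subseteq S^k$ for some $k$ and some language $S$ with $p_S(n)=O(n^\beta)$. They write $d_0(x)$ for the least $k$ that is possible with $p_S$ bounded.

Their main theorem says that $p_x(n)=O(n)$ if and only if $d_0(x)\le2$. For complexity $O(n^\alpha)$ they prove $c(x)\le\min(\alpha,2\alpha-2)$, and for $2<\alpha<3$ they give examples with $c(x)\ge\alpha-2$. They ask whether a word of quadratic or subquadratic complexity can have positive cost. They also ask whether a word can have $c(x)=0$ and $d_0(x)=\infty$.

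**Theorem C.**

1. *For every infinite word $x$ there is a language $S$ with $\mathrm{Fac}(x)\subseteq S^2$ and $p_S(n)\le30\,p_x(8n)/n+12$ for all $n\ge1$.*
2. *Let $g$ be a gauge with $g(n)/n$ nondecreasing. There is a word $x$ with $p_x=\Theta(g)$ such that $\mathrm{Fac}(x)\subseteq S^k$, for any $k$, implies $\sum_{n\ge1}p_S(n)/g(n)=\infty$.*

Taking $g(n)=n^\alpha$ shows that, for every $\alpha\ge1$, the largest cost of a word of complexity $O(n^\alpha)$ is exactly $\alpha-1$. Taking $g(n)=n\log^2(2n)$ gives a word with $c(x)=0$ and $d_0(x)=\infty$. So both questions have positive answers.

### 1.4 Differences of the complexity function

Cassaigne [1] proved that $p(n)=O(n)$ implies $s(n)=O(1)$. For $p(n)=O(n^\alpha)$ he obtained $s(n)=O(n^{3\alpha-3})$, and asked whether $O(n^{\alpha-1})$ holds.

Greenfeld, Leemann, Moreira and Zelmanov [7] recently answered this negatively. For each $\alpha>1$ they construct a word with $p(n)=O(n^\alpha)$ and $\limsup s(n)/(n^{\alpha-1}\log n)>0$. They also construct a word with $p(n)\le n^{3+o(1)}$ for which $p(n+1)/p(n)\not\to1$. As they record, convergence was known when $p(n)=O(n^\alpha)$ with $\alpha<4/3$. We close both gaps.

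**Theorem D.** *Let $x$ be aperiodic.*

1. *There is an absolute constant $C$ such that, for $n\ge2$ and $\delta=p(3n)/n$,*
$$\max_{n\le m\le2n}s(m)+\sum_{m=n}^{2n-1}|s(m+1)-s(m)|\le C\,\delta\log\delta .$$
*In particular, $p(n)=O(n^\alpha)$ implies $s(n)=O(n^{\alpha-1}\log n)$.*
2. *If $p(n)/n$ has a finite limit, that limit is an integer.*
3. *If $p(n)=O(n^3)$, then $p(n+1)/p(n)\to1$.*

*Part 3 is optimal: for every function $\psi(n)\to\infty$ there is a word with $p(n)=O(\psi(n)n^3)$ and $\limsup p(n+1)/p(n)>1$.*

Heinis [8] proved that the limit in part 2 cannot lie in $(1,2)$. We recall integrality being attributed to Cassaigne, as a conjecture or an unpublished result, but we know of no published proof.

### 1.5 Sources of the methods

The proof of Theorem B borrows from grammar compression the ideas of treating runs as symbols, using growing length thresholds, and cutting at local minima of a random order [9, 11, 12]. Those works bound the total size of a grammar for a finite word. Here we need a size bound at each of infinitely many scales, together with the two-sided length bounds (B1) and (B2). The induction in §2 supplies these.

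Theorem C(1) uses the counting of leftmost occurrences from [12, 14]. Theorem D(1) adapts the argument of Kempa and Kociumaka [10] for counting runs in the Burrows–Wheeler transform. All proofs are given in full. Sections 4 and 5 are independent of Sections 2 and 3.

We shall use the bi-infinite word $y=\cdots\#\#\#x_0x_1\cdots$, where $\#$ is a new letter and $x_0$ is at position $0$. For aperiodic $x$,
$$p_y(n)=p_x(n)+n\le2p_x(n).\tag{1}$$

## 2. Proof of Theorem B

### 2.1 Sufficiency

Assume (B1)–(B3), and put $\ell=2^k$. By (B2), a factor of $x$ of length $\ell$ meets the images of at most two runs of $x^{(k)}$.

If it lies in the image of one run, it is determined by the letter of that run and one of at most $4\ell$ offsets. Otherwise it is determined by a two-letter factor of $x^{(k)}$ and the position of the junction between the runs. Since $|A_k|\le p_{x^{(k)}}(2)$, we get
$$p_x(\ell)\le5\ell\,p_{x^{(k)}}(2)=O(g(\ell)).$$
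As $p_x$ is nondecreasing and $g$ is a gauge, $p_x=O(g)$.

### 2.2 The induction for necessity

Suppose $p_x=O(g)$. After multiplying $g$ by a constant, we may assume $p_y\le g$. If $p_x\le g$, the factor 2 suffices by (1). Let $D\ge100$ be a sufficiently large integer depending only on $\alpha$.

We construct sets of cuts $\mathbb Z=C_0\supseteq C_1\supseteq\cdots$, each unbounded above and containing all $i\le0$. Let $y_k$ be the word obtained from $y$ by marking each position $i$ with the number $\max\{j\le k:i\in C_j\}$. Let $P_k$ be the complexity function of $y_k$.

A *block* of level $k$ is a marked word $y_k[i,i')$, where $i<i'$ are consecutive elements of $C_k$. A *run* is now a maximal sequence of consecutive equal blocks. A *boundary* is a position at which a run starts. The negative positions form one infinite run. All other runs are finite, because $x$ is aperiodic. Lengths are always measured in positions of $y$.

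With $\ell=2^k$, we maintain three properties:

- **(a)** every block has length at most $4\ell$;
- **(b)** every run has length at least $\ell$;
- **(c)** $P_k(n)\le\bigl(1+\sqrt{D\ell/n}\,\bigr)g(n)$ for all $n\ge D\ell$.

They hold for $k=0$. Assume they hold for $k$. Property (a) has the following consequence.

> **(V)** The word $y_k[i-4\ell,i+4\ell]$ determines whether $i$ is a boundary and, if so, the two blocks adjacent to $i$.

### 2.3 Merging blocks

Call a run *short* if its length is less than $2\ell$, and *long* otherwise. Only finitely many marked words occur as short runs, and adjacent runs are different marked words. Fix a total order $\prec$ on this finite set of words; it will be chosen in §2.4.

A *stretch* is a maximal sequence of consecutive short runs. Every stretch has a first run, but it may be infinite to the right.

**Rule 1.** Let $r_1r_2\cdots$ be a stretch with at least two runs. Split it before every $r_j$ such that $j\ge3$, the run $r_{j+1}$ belongs to the stretch, and $r_{j-1}\succ r_j\prec r_{j+1}$. Call the resulting pieces *groups*.

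Each group has at least two runs. After its first run is removed, a group has no interior local minimum, so it first increases and then decreases. Groups are therefore finite, and:

> **(M)** A group of $m$ runs contains $\lceil m/2\rceil$ consecutive runs forming a strictly monotone sequence.

Divide each group from left to right into pairs of runs, ending with a triple if the number of runs is odd. Merge each pair or triple into one new block.

**Rule 2.** A stretch consisting of a single run $r$ is followed by a long run $b^e$, where $b$ is a block. Let $j$ be least with $j|b|\ge\ell$. If $(e-j)|b|\ge2\ell$, merge $rb^j$ into one new block. Otherwise merge $rb^e$.

All other blocks are left unchanged. This defines $C_{k+1}$.

In Rule 2 we have $j|b|\le4\ell$, so the absorbed power of $b$ has length in $[\ell,6\ell]$. Under either rule, a merged block thus has length in $[2\ell,8\ell]$. It is a product of two or three powers of old blocks, each power having length in $[\ell,6\ell]$. Every unchanged block belongs to a sequence of consecutive equal unchanged blocks of total length at least $2\ell$. This proves (a) and (b) at level $k+1$.

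**Lemma 1.** *Let $m\ge3$. Suppose that neither of the positions $i,i'$ lies in a group of more than $m$ runs, and that*
$$y_k[i-5m\ell,\,i+5m\ell]=y_k[i'-5m\ell,\,i'+5m\ell].$$
*Then $y_{k+1}(i)=y_{k+1}(i')$.*

*Proof.* By (V), the boundaries within distance $(5m-4)\ell$ of $i$ correspond under translation to those near $i'$.

Suppose $i$ lies in a group $G$. The fact that $G$ is a group is certified by its own runs and at most two further runs on each side. On each side we stop if we reach a long run, and we need only know that it is long. All this is determined by the letters and boundaries within distance $(2m+4)\ell\le(5m-4)\ell$ of $i$. So $i'$ occupies the same place in an identical group.

Suppose $i$ lies in a block formed by Rule 2 and starting at position $u$. That application of the rule is certified by the letters and boundaries in $[u-2\ell,u+8\ell]$. These lie within distance $10\ell\le(5m-4)\ell$ of $i$. So $i'$ occupies the same place in an identical merged block.

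The same arguments apply with $i$ and $i'$ exchanged. In the remaining case neither position lies in a merged block, and each belongs to $C_{k+1}$ exactly when it belongs to $C_k$. ∎

### 2.4 Choosing the order

For an integer $m\ge\sqrt D$, consider a factor $W$ of $y_k$ of length $2m^2\ell$. By (V), the runs lying at distance more than $4\ell$ from both ends of an occurrence of $W$ depend only on $W$. Call $W$ *$m$-bad* if these runs include $\lceil m/2\rceil$ consecutive short runs forming a strictly monotone sequence. Let $\mathrm{bad}(m)$ be the number of $m$-bad factors.

Choose $\prec$ uniformly at random. A given sequence of $\lceil m/2\rceil$ short runs is strictly monotone with probability at most $2/\lceil m/2\rceil!$. By (b), each $W$ contains at most $2m^2$ such sequences. By (c), there are at most $2(2m^2)^\alpha g(\ell)$ words $W$. Hence
$$\mathbb E\,\mathrm{bad}(m)\le\frac{4(2m^2)^{\alpha+1}}{\lceil m/2\rceil!}\,g(\ell)\le4^{-m}g(\ell)$$
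for all $m\ge\sqrt D$, provided $D$ is large in terms of $\alpha$. We can therefore fix an order for which
$$\sum_{m\ge\sqrt D}2^m\,\mathrm{bad}(m)\le g(\ell).\tag{2}$$

### 2.5 Verifying (c) at the next level

Let $n\ge2D\ell$. Put $\varepsilon=\sqrt{\ell/n}$ and $m_0=\lceil1/\varepsilon\rceil$, so that $m_0\ge\sqrt D\ge10$.

For an interval $I$ of $n$ positions, let $m\ge m_0$ be least such that every group meeting $I$ has at most $m$ runs. Let $I^+$ be $I$ enlarged by $5m\ell$ on both sides. By Lemma 1, the restriction of $y_{k+1}$ to $I$ is determined by $m$ and the restriction of $y_k$ to $I^+$.

Intervals with $m=m_0$ therefore give at most $P_k(n+10m_0\ell)$ different words.

If $m>m_0$, some group of exactly $m$ runs meets $I$. It lies within distance $2m\ell$ of $I$, and so at distance more than $4\ell$ from both ends of $I^+$. Moreover $|I^+|=n+10m\ell\le2m^2\ell$. By (M), extending $I^+$ to the right to length $2m^2\ell$ gives an $m$-bad factor. So intervals with this value of $m$ give at most $\mathrm{bad}(m)$ different words.

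Using (2), we obtain
$$P_{k+1}(n)\le P_k(n+10m_0\ell)+2^{-m_0}g(\ell).$$
Now $10m_0\ell\le20\varepsilon n$, $2^{-m_0}\le\varepsilon$ and $\sqrt D\,\varepsilon\le1$. By convexity, $(1+20\varepsilon)^\alpha\le1+21^\alpha\varepsilon$. Therefore
$$\frac{P_{k+1}(n)}{g(n)}\le(1+\sqrt D\,\varepsilon)(1+20\varepsilon)^\alpha+\varepsilon\le1+\bigl(\sqrt D+2\cdot21^\alpha+1\bigr)\varepsilon\le1+\sqrt{2D}\,\varepsilon,$$
again provided $D$ is large in terms of $\alpha$. This is (c) at level $k+1$, and the induction is complete.

### 2.6 The desubstitution

Let $x^{(k)}$ be the sequence of level-$k$ blocks starting from position $0$, each block being regarded as a letter. The marks in a block of level $k+1$ determine its decomposition into blocks of level $k$. This decomposition defines $\sigma_k$. Properties (B1), (B2) and (B4) have already been checked.

For (B3), let $ab$ be a factor of $x^{(k)}$ with $a\ne b$, and choose a boundary $i$ at which it occurs. For $0\le t<\ell$, consider the word $y_k[i-t-4\ell,\,i-t+5\ell)$. By (b), its middle $\ell$ positions contain exactly one boundary. By (V), the word therefore determines both $t$ and $ab$. So the number of such factors $ab$ is at most
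$$P_k(9\ell)/\ell\le P_k(D\ell)/\ell\le2D^\alpha g(\ell)/\ell.$$
Since the runs of $x^{(k)}$ are finite, every letter begins one of these factors. The same bound thus holds for the number of factors $aa$. This proves Theorem B. ∎

## 3. Proof of Theorem A

Think of each $a\in B$ as a register holding the word $w_i(a)$ at time $i$. A step takes a power of the word in one register. It either appends this power to another register or overwrites that register with it. The increment is the length of the power.

### 3.1 Necessity

If $x=uv^\omega$ with $u,v$ nonempty, build $u$ in register $c$ and $v$ in another register, one letter at a time. Then append $v^2,v^4,v^8,\dots$ to $c$. Condition (C) holds for large $h$.

Now let $x$ be aperiodic with $p_x(n)\le Kn$. Theorem B with $g(n)=Kn$ gives a desubstitution satisfying (B2) and (B4), with $|A_k|\le d$ for all $k$. Here $d$ is at most an absolute constant times $K$. Call $\sigma_0\cdots\sigma_{k-1}(a)$ the *value* of $a\in A_k$.

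We use $2d$ ordinary registers and one further register $c$, and proceed in stages. At the start of stage $k$, the values of the letters of $A_k$ are held in at most $d$ ordinary registers. The other ordinary registers are free. Register $c$ holds the value of the first letter of $x^{(k)}$. For $k=0$ this is arranged by the choice of $\pi$.

In stage $k$, consider each $a\in A_{k+1}$.

- If $\sigma_k(a)$ is a letter, the value of $a$ is already stored, and we do nothing.
- Otherwise, by (B4), we build its value in a free register with one overwriting step and one or two appending steps. If $a$ is the first letter of $x^{(k+1)}$, we also build its value in $c$ in the same way.

At the end of the stage, registers that are no longer needed become free.

Stage $k$ has at most $3d+3$ steps, all with increments in $[2^k,6\cdot2^k]$. Put $h=4(3d+3)$. If $j\ge i+h$, then step $j$ occurs at least four stages after step $i$. Hence $q_j\ge\frac{16}{6}q_i\ge2q_i$.

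Register $c$ always holds a prefix of $x$, and its length never decreases. If this prefix were eventually equal to a fixed word $u$, then (B2) would give $x=u^\omega$. So its length tends to infinity, and we have an elementary expansion satisfying (C).

### 3.2 Sufficiency

Assume (C), and fix $n\ge1$. Let $F_i$ be the set of length-$n$ factors of all words held in any register up to time $i$. Every length-$n$ factor of $x$ lies in some $F_i$, and $|F_0|\le|B|$.

Step $i$ creates a word $uv^e$ with $|v^e|=q_i$. Here $v$ is a word held at time $i-1$, and $u$ is either such a word or empty. A new factor must end inside $v^e$. It must also either cross the junction between $u$ and $v^e$, or lie in $v^e$ and cross a junction between two copies of $v$. In each of these two cases, it is determined by the position of the junction within it. Thus
$$|F_i\setminus F_{i-1}|\le\min(q_i,2n).\tag{3}$$

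Let $t$ be the first index with $q_t\ge n$; it exists by (C). Summing geometric series in each residue class modulo $h$ gives $\sum_{i<t}q_i\le2hn$. Put $T=t+h-1$. By (3) and (C),
$$|F_T|\le|B|+4hn,\qquad q_i\ge n\quad\text{for all }i>T.$$

Call a step $i>T$ *exceptional* if $0<|u|<n$. Once a register has been modified after time $T$, it always holds a word of length at least $n$. So there are at most $|B|$ exceptional steps. By (3), they add at most $2|B|n$ factors.

For a nonempty word $w$, let $\mathrm{pre}(w)$ be the length-$n$ prefix of $www\cdots$, and let $\mathrm{suf}(w)$ be the length-$n$ suffix of $\cdots www$. At every step $i>T$ we have $\mathrm{suf}(uv^e)=\mathrm{suf}(v)$. Unless the step is exceptional, $\mathrm{pre}(uv^e)$ equals $\mathrm{pre}(u)$ or $\mathrm{pre}(v)$. Hence, on all the words held from time $T$ onwards, $\mathrm{suf}$ takes at most $|B|$ values and $\mathrm{pre}$ takes at most $2|B|$ values.

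A factor added by a nonexceptional step $i>T$ crosses the middle of $\mathrm{suf}(u)\,\mathrm{pre}(v)$ or of $\mathrm{suf}(v)\,\mathrm{pre}(v)$. There are at most $2|B|^2$ such words over all these steps. Altogether,
$$p_x(n)\le|B|+\bigl(4h+2|B|+2|B|^2\bigr)n.\qquad∎$$

This argument uses only that every factor of $x$ occurs in some $w_i(a)$. So the theorem does not depend on our requiring the $w_i(c)$ to be prefixes of $x$.

## 4. Proof of Theorem C

### 4.1 The upper bound

Put all factors of length at most 2, including the empty word, into $S$.

For a longer factor $w$, let $\ell$ be the power of 2 with $3\ell\le|w|<6\ell$. Let $[i,i+|w|)$ be the leftmost occurrence of $w$ in $x$. Cut this occurrence at the multiple $t$ of $\ell$ lying in $[i+\ell,i+2\ell)$, and put both pieces into $S$. Both have length in $[\ell,5\ell)$. Clearly $\mathrm{Fac}(x)\subseteq S^2$.

Let $T_\ell$ be the set of cutting positions used with a given $\ell$. Suppose $t\in T_\ell$ and $t\ge3\ell$. For every $j\in(t-3\ell,t-2\ell]$, the interval $[j,j+8\ell)$ contains the leftmost occurrence of a factor. It is therefore itself a leftmost occurrence. Different pairs $(t,j)$ thus give different factors of length $8\ell$, and
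$$|T_\ell|\le p(8\ell)/\ell+2.$$

A word of $S$ of length $n\ge3$ begins or ends at a point of some $T_\ell$ with $n/5<\ell\le n$. There are at most three such $\ell$. Hence $p_S(n)\le6\,(5p(8n)/n+2)$. For $n\le2$ the bound is immediate.

### 4.2 The lower bound

Let $N_j$ be the largest power of 2 not exceeding $g(2^j)/(2^jg(1))$. Then $N_0=1$, the ratios $N_{j+1}/N_j$ are bounded positive integers, and $2^jN_j=\Theta(g(2^j))$. Put
$$\Omega_j=\{1,\dots,N_{j+1}/N_j\}\times\{j\bmod2\},\qquad W_j=\Omega_0\Omega_1\cdots\Omega_{j-1}.$$
The sets $\Omega_j$ lie in one finite alphabet, consecutive ones are disjoint, and $|W_j|=N_j$.

Define $Z$ of the empty word to be empty, and $Z(\omega a)=Z(\omega)\,a\,Z(\omega)$. For $\omega=\omega_0\cdots\omega_{j-1}$ and $1\le i<2^j$, the $i$-th letter of $Z(\omega)$ is $\omega_{\nu(i)}$, where $\nu$ is the 2-adic valuation. With a new letter $\diamond$, set
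$$x=\prod_{j\ge1}\ \prod_{\omega\in W_j}\bigl(Z(\omega)\,\diamond\bigr),$$
taking each inner product in lexicographic order.

The stages before stage $j$ have total length at most $2^jN_j$. From stage $j$ onwards, $x$ is a concatenation of words $Z(\omega)a$ of length $2^j$, with $\omega\in W_j$ and $a$ a letter. From one such word to the next, $\omega$ either stays the same or passes to its cyclic lexicographic successor. So there are $O(N_j)$ different adjacent pairs of these words, and $p_x(2^j)=O(2^jN_j)$. Hence $p_x=O(g)$.

Now choose independent uniform letters $\omega_j\in\Omega_j$ and an independent Haar-random 2-adic integer $z$. Put $Y_i=\omega_{\nu(z+i)}$ for $i\ge0$. This almost surely defines an infinite word $Y$. Its distribution is shift-invariant, and all its factors are factors of $x$.

We claim that the first $2^{j+2}$ letters of $Y$ determine $z\bmod2^j$ and $\omega_0,\dots,\omega_{j-1}$. Suppose $r<j$ and $z\bmod2^r$ is known. At least eight positions $i$ of this prefix satisfy $2^r\mid z+i$, and they fall alternately into two classes. On one class the letter is always $\omega_r$. On the other, both $\omega_{r+1}$ and $\omega_{r+2}$ occur, and these letters differ. This identifies $\omega_r$ and $z\bmod2^{r+1}$. The claim follows by induction.

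Consequently, for every nonempty word $u$,
$$\mathbb P(Y\text{ begins with }u)=O(1/g(|u|)).\tag{4}$$
Summing (4) over the factors of a given length shows that $p_x=\Omega(g)$.

Suppose $\sum_np_S(n)/g(n)<\infty$. By (4), shift-invariance and the Borel–Cantelli lemma, almost surely only finitely many words of $S$ begin at each position of $Y$. By induction on $k$, only finitely many prefixes of $Y$ then belong to $S^k$. Hence $\mathrm{Fac}(x)\not\subseteq S^k$. ∎

## 5. Proof of Theorem D

By (1), it suffices to prove parts 1–3 for $y$. In §§5.1–5.3, factors and the functions $p,s$ refer to $y$. Every factor then extends on both sides, and $s(m)\ge1$ for all $m$.

Let $r(w)+1$ be the number of letters $b$ for which $wb$ is a factor. Then $s(m)=\sum_{|w|=m}r(w)$. A factor is *right special* if $r(w)>0$. *Left special* factors are defined symmetrically, and a factor that is both is *bispecial*. There are at most $s(m)$ right special factors of length $m$, and at most $s(m)$ left special ones.

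### 5.1 Light factors

Fix $n\ge2$ and put $\delta=p(3n)/n$. For $|u|\le n$, let $E(u)$ be the number of factors of length $n$ beginning with $u$.

A factor $ub$ of length at most $n$, where $b$ is a letter, is *light* if $E(ub')\ge E(ub)$ for some letter $b'\ne b$. In that case $E(ub)\le E(u)/2$. Therefore:

> **(L)** For $T\ge1$, a factor of length $n$ has at most $1+\log T$ light prefixes $v$ with $E(v)\le T$.

**Lemma 2.** *If $ub$ is light and $|u|\ge n/2$, then $E(ub)\le4\delta$.*

*Proof.* Take $b'$ as in the definition, and write $u=u_0\cdots u_{t-1}$. If $ub$ and $ub'$ had periods $q,q'\le n/4$ respectively, then
$$b=u_{t-q}=u_{t-q-q'}=u_{t-q'}=b',$$
a contradiction. So one of these two words, say $v$, has no period at most $n/4$.

For each length-$n$ factor $w$ beginning with $v$, and each integer $0\le j\le n/4$, choose a factor of length $3n$ in which $w$ occurs at position $j$. Two occurrences of $v$ cannot be at distance at most $n/4$, so the chosen factor determines $j$ and then $w$. Thus $E(v)\,n/4\le p(3n)$. Finally, $E(ub)\le E(v)$. ∎

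### 5.2 Parts 1 and 2

List the factors of length $2n+1$ in the form $zb$, with $b$ a letter. Sort them lexicographically by the reversal of $z$, breaking ties arbitrarily. A *break* is a pair of consecutive entries $zb,z'b'$ such that $b\ne b'$ and $z,z'$ have a common suffix of length at least $n$. Let $R$ be the number of breaks.

Take a break and an integer $t\in[n/2,n)$, and let $u$ be the common suffix of $z,z'$ of length $t$. One of $ub,ub'$ is light, say $ub$. Choose a factor $Z$ of length $3n$ in which $zb$ starts at position $t$, counting from $0$. Then $ub$ is a light prefix, of length $t+1$, of the last third of $Z$.

The pair $(Z,t)$ determines $zb$, so it arises from at most two breaks. By Lemma 2 and (L), each $Z$ arises with at most $\log(8\delta)$ values of $t$. There are at least $n/3$ integers $t$ in $[n/2,n)$, so
$$R\le6\delta\log(8\delta).\tag{5}$$

Let $w$ be a factor with $n\le|w|\le2n$. The entries $zb$ for which $z$ ends in $w$ form an interval $I_w$ of the list. Their last letters take exactly $r(w)+1$ values, so $I_w$ contains at least $r(w)$ breaks. Hence $s(m)\le R$ for $n\le m\le2n$.

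If $|w|<2n$, then $I_w$ is the concatenation of the intervals $I_{aw}$, where $aw$ ranges over the left extensions of $w$. Two adjacent subintervals have a last letter in common unless there is a break at their junction. So
$$r(w)\le\sum_a r(aw)+R_w,$$
where $R_w$ is the number of breaks at these junctions. For such a break, $w$ is the longest common suffix of $z$ and $z'$. Each break is therefore counted for at most one $w$, and
$$\sum_{m=n}^{2n-1}\max\bigl(s(m)-s(m+1),\,0\bigr)\le R.$$
The total variation of $s$ on $[n,2n]$ is thus at most $s(2n)-s(n)+2R\le3R$. With (5), this proves part 1.

For part 2, suppose $p(n)/n\to\lambda<\infty$. By part 1, the integer-valued function $s$ changes value a bounded number of times on $[n,2n]$. So it is constant on some interval $[m,m')\subseteq[n,2n]$ of length $\Omega(n)$. Its value there is
$$\frac{p(m')-p(m)}{m'-m}=\lambda+o(1).$$
Hence $\lambda$ is an integer.

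### 5.3 Part 3

Assume $p(n)=O(n^3)$. Let $\beta(n)$ be the number of bispecial factors of length $n$. We first prove that
$$\beta(n)=o(p(n)).\tag{6}$$

Prefixes of a bispecial factor are left special, and its suffixes are right special. So $\beta(n)\le s(j)\,s(n-j)$ for $1\le j\le n$. Dividing by $s(j)$ and summing gives
$$\beta(n)\sum_{j=1}^n\frac1{s(j)}\le p(n).$$
This proves (6) if $\sum_j1/s(j)$ diverges.

Suppose the series converges. By the Cauchy–Schwarz inequality,
$$\lfloor n/2\rfloor^2\le p(n)\sum_{n/2\le j<n}\frac1{s(j)},$$
so $\rho_n:=p(n)/n^2\to\infty$. Fix $T\ge1$, and for $1\le t<n$ define:

- $G_t$, the number of light factors $v$ of length $t+1$ with $E(v)>T$;
- $L_t$, the number of factors of length $2n$ whose second half has a light prefix $v$ of length $t+1$ with $E(v)\le T$.

Write a bispecial factor of length $n$ as $w=w'u$ with $|u|=t$. It has a right extension $wb$ for which $ub$ is light. If $E(ub)>T$, then $w$ is determined by $ub$ and the left special factor $w'$. Otherwise, place $wb$ at position $t$ in a factor of length $2n$. That factor is counted by $L_t$ and determines $w$. Thus, for every $t$,
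$$\beta(n)\le s(n-t)\,G_t+L_t.\tag{7}$$

The words $v$ with $|v|\le n$ and $E(v)>T$ form a tree under the prefix order, with at most $p(n)/T$ leaves. Every light word in this tree has a sibling in the tree. In a rooted tree, the number of vertices that have a sibling is at most twice the number of leaves. Together with (L), this gives
$$\sum_t s(n-t)\le p(n),\qquad\sum_tG_t\le\frac{2p(n)}T,\qquad\sum_tL_t\le p(2n)(1+\log T).$$

By Markov's inequality, there is a $t$ for which each of $s(n-t)$, $G_t$ and $L_t$ is at most four times its average. For this $t$, (7) yields
$$\beta(n)=O\!\left(\frac{p(n)^2}{n^2T}+\frac{p(2n)(1+\log T)}n\right).$$
Take $T=\rho_n^2$ and use $p(2n)=O(n^3)$. Then $\beta(n)/p(n)=O\bigl((1+\log\rho_n)/\rho_n\bigr)\to0$. This proves (6).

Next,
$$s(n+1)-s(n)=\sum_{|w|=n}\Bigl(\sum_a r(aw)-r(w)\Bigr).$$
Each term is bounded in terms of the alphabet, and it vanishes unless $w$ is bispecial. So $s(n+1)-s(n)=o(p(n))$ by (6). For every fixed $J$ it follows that
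$$J\,s(n)\le\sum_{j=1}^Js(n-j)+o(p(n))\le(1+o(1))\,p(n).$$
Since $J$ is arbitrary, $s(n)/p(n)\to0$. This proves part 3.

### 5.4 Optimality of the cubic bound

We may assume that $\psi$ is nondecreasing. Take integers $0=t_0<t_1<\cdots$ with $t_k\equiv k\pmod2$, growing quickly as specified below, and put $N_k=2^{t_k}$.

Let $H$ be the walk with steps $\pm1$ that satisfies $H(t_k)=k$ and, between $t_k$ and $t_{k+1}$, first rises and then falls. Then $0\le H(t)\le t$ and $\sum_t2^{-H(t)}<\infty$. Put
$$F=\{1\}\cup\{2^t:t\ge1,\ H(t)>H(t-1)\}.$$
Let $U_m$ be the set of words $u_1\cdots u_m$ over $\{0,1,2,3\}$ with $u_i=0$ for $i\notin F$, and let $\phi(m)=|U_m|$. For $2^t\le m<2^{t+1}$ we have $\phi(m)=2^{t+H(t)+2}$. Hence
$$m\le\phi(m)\le4m^2,\qquad\phi(2m)\le4\phi(m),\qquad\sum_m\frac1{\phi(m)}<\infty,\qquad\phi(N_k)=2^{k+2}N_k.$$

Let $a,b$ be new letters, and let $\tilde v$ denote the reversal of $v$. Set
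$$x=\prod_{k\ge1}\ \prod_{u,v\in U_{N_k}}b^{3N_k}\,u\,a^{N_k}\,\tilde v .$$
Stage $k$ has length $96\cdot4^kN_k^3$. Choose each $t_k$ so large that $\psi(N_k)\ge4^k$ and the earlier stages have total length at most $N_k$.

Let $\mathcal E_m$ consist of the length-$m$ factors of the words $b^mua^m$ and their reversals, where $u\in U_{N_k}$ and $N_k\ge m/3$. We claim that $|\mathcal E_m|=O(m\phi(m))$. Up to reversal, there are three cases.

- At most three values $N_k$ lie in $[m/3,2m)$, and each contributes $O(m\phi(m))$ factors.
- If $N_k\ge2m$ and the factor starts no later than position $m$ of $u$, it lies in a word of $b^mU_{2m}$. There are $O(m\phi(m))$ such factors in total.
- If it starts later, it covers at most one position of $F$. It then has the form $wa^i$, where $w$ is a word over $\{0,1,2,3\}$ with at most one nonzero letter. There are $O(m^2)$ such words.

This proves the claim. If $N_k\le m<N_{k+1}$, every length-$m$ factor starting after stage $k$ belongs to $\mathcal E_m$. So
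$$p_x(m)=O\bigl(4^kN_k^3+m\phi(m)\bigr)=O(\psi(m)m^3).$$

Finally, let $N=N_k$ and $n=3N-1$. At most $N$ factors of length $n$ start before stage $k$. Any other length-$n$ factor outside $\mathcal E_n$ meets both $u$ and $\tilde v$ in one of the words $ua^N\tilde v$ of stage $k$. For some $j\ge1$, it misses exactly the first $j$ letters of $u$ or exactly the last $j$ letters of $\tilde v$. For each $j$ there are at most $2\phi(N)^2/\phi(j)$ possibilities. Since $\sum1/\phi(j)$ converges,
$$p_x(n)=O\bigl(N+N\phi(N)+\phi(N)^2\bigr)=O(\phi(N)^2).$$

On the other hand, deleting the last letter of the words $ua^N\tilde v$ gives $\phi(N)^2/4$ right special factors of length $n$, because $1\in F$. So $s(n)/p(n)$ is bounded away from zero along the sequence $n=3N_k-1$. This completes the proof of Theorem D. ∎
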